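# Two-query PCPs with polynomial alphabet and error $2^{-(\log n)^{1/3-o(1)}}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dinur and Meir construct polynomial-size two-query projection PCPs with soundness error $\varepsilon$ and answers of $\mathrm{poly}(1/\varepsilon)$ bits. Later work reduced the exponent, but the answer length remained polynomial in $1/\varepsilon$. As a result, Label Cover was known to be NP-hard to approximate only within polylogarithmic factors. We construct polynomial-size two-query projection PCPs with perfect completeness, answers of $O(\log n)$ bits, and error $2^{-(\log n)^{1/3-o(1)}}$. The verifier performs a curve-versus-point test on a unipotent matrix group, along curves twisted by the Frobenius map.

## 1. Introduction

A *projection game*, or Label Cover instance, is a bipartite multigraph with a set of labels at each vertex. Each edge carries a map from the labels of its left endpoint to those of its right endpoint. The *value* is the largest fraction of edges whose maps are respected by one labeling. A reduction to such games is the same as a two-query projection PCP. The *answer length* is the logarithm of the alphabet size. Logarithms are to base 2.

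### Previous results

The following constructions have perfect completeness and soundness error $\varepsilon$.

| Source | Size | Answer length |
|---|---|---|
| Parallel repetition [Raz] | $n^{O(\log(1/\varepsilon))}$ | $O(\log(1/\varepsilon))$ |
| Dinur–Meir [DM, Theorem 1.1], and the earlier construction from [RS, AS], for $n^{-\kappa}\le\varepsilon\le1/\mathrm{polylog}\,n$ | $n^{O(1)}$ | $\mathrm{poly}(1/\varepsilon)$ |
| Moshkovitz–Raz [MR], Dinur–Harsha [DH] | $n^{1+o(1)}\mathrm{poly}(1/\varepsilon)$ | $\mathrm{poly}(1/\varepsilon)$ |
| Dinur–Steurer [DS], for any fixed $\alpha>0$ | $n^{O_\alpha(1)}$ | $O_\alpha(\varepsilon^{-\alpha})$ |

To our knowledge, the smallest error previously achieved with polynomial size and polynomial alphabet is $(\log n)^{-c}$ for every constant $c$, due to [DS]. Larger gaps for Label Cover required superpolynomial reductions.

Recent two-query constructions improve other parameters. They achieve quasilinear size at constant or inverse polylogarithmic error ([BMVY]; see also [DOV, §1.2]), or nearly optimal constant alphabets with imperfect completeness [MZ]. Much smaller errors are known with more than two queries [RS, DFKRS, DHK].

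### New results

**Theorem 1.** Every language in NP has a two-query projection PCP with perfect completeness, $O(\log n)$ random bits, alphabet size $n^{O(1)}$, and soundness error
$$2^{-(\log n)^{1/3}/(\log\log n)^{2/3}}.$$
In particular, for Label Cover instances of total description length $N$, it is NP-hard under deterministic polynomial-time reductions to distinguish value $1$ from value at most $2^{-(\log N)^{1/3-o(1)}}$.

This is one point of a tradeoff that covers the whole range of the Dinur–Meir theorem.

**Theorem 2.** Let $1/n\le\varepsilon\le1/\log n$, and put $\rho=\sqrt{\log^3(1/\varepsilon)/\log n}$. Then 3-colorability of $n$-vertex graphs has a two-query projection PCP with perfect completeness, soundness error $\varepsilon$, $O(\log n)$ random bits, and answer length
$$O\big((2^\rho-1)\log n\,\log\log n\big).$$
The implied constants are absolute.

The answer length is therefore $(1/\varepsilon)^{o(1)}$ whenever $(\log n)^{\omega(1)}\le1/\varepsilon\le n^{o(1)}$.

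We do not prove the sliding scale or projection games conjectures [BGLR, Mo], which ask for inverse polynomial error. Our proof length is polynomial rather than nearly linear. The Feige–Kilian barrier [FK] discussed in [DM] concerns derandomized parallel repetition, which we do not use.

Both theorems follow from the next one.

**Theorem 3.** Let $p\ge2$ be a power of two, and let $t,a$ be integers with $2\le t\le a\le h:=p^t$. Given a graph with fewer than $h^{a^2}$ vertices, one can construct a projection game with the following properties.

- It has $h^{O(a^2)}$ edges. They can be listed, and their maps evaluated, in time $h^{O(a^2)}$.
- Left labels have $O(pat\log a\,\log h)$ bits, and right labels have $O(\log h)$ bits.
- Its value is $1$ if the graph is 3-colorable, and at most $1/(2h)$ otherwise.

*Proof of Theorems 1 and 2.* Assume $n$ is large. Put $k=\log(1/\varepsilon)$ and $a=\lceil\sqrt{(\log n)/k}\,\rceil+1$.

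If $\rho\le1$, take $p=2$ and $t=\lceil k\rceil\le a$. The answer length is $O(at^2\log a)=O(\rho\log n\log\log n)$.

If $\rho>1$, take $t=a\le k+2$ and $p=2^{\lceil k/t\rceil}\le2^{\rho+1}$. The answer length is $O(pa^2k\log a)=O(2^\rho\log n\log\log n)$.

In both cases $k\le\log h=O(k)$. Hence $a\le\log n\le h$ and $n<h^{a^2}=n^{O(1)}$. With $O(\log n)$ random bits we can sample an edge so that each has at most twice its uniform probability. The error is then at most $1/h\le\varepsilon$, which proves Theorem 2.

For Theorem 1, reduce to 3-colorability and take $\rho=1/\log\log n$. ∎

### The idea

A standard algebraic PCP encodes $h^{a^2}$ symbols by a polynomial of individual degree below $h$ in the entries of an $a\times a$ matrix $M$. Its restriction to a line can have degree $h$ or more. We can rewrite it as a polynomial of individual degree below $p$ in the entrywise powers $M,M^{[p]},\dots,M^{[p^{t-1}]}$, but on an ordinary line this saves nothing.

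We embed the space of matrices $M$ in a group of dimension $O(a^2)$ that carries $t$ copies $Y_1,\dots,Y_t$ of $M$. Locally, these copies can be moved independently. We move $Y_i$ by a multiple of $s^{1/p^{i-1}}$, so that all the powers $Y_i^{[p^{i-1}]}$ are linear in $s$ at once. The moves have rank one, so building the encoding from minors lowers the degree further, below $\log n$.

The local moves generate the whole group. Soundness rests on an agreement theorem for these moves (Theorem 8).

**Borrowed ideas.** Power substitution appears in [DFKRS], zero testing by ideal membership in [BS], and aggregation along curves in [ALMSS]. The use of Frobenius twists was suggested by Steinberg's tensor product theorem [St]. Expanders and codes from unipotent groups appear in [KO, DLZ]. Matching local lists is a theme of [DD, BM].

## 2. Conventions and cited tools

Fix $p,t,a,h$ as in Theorem 3. Let $\mathbb F$ be the field of size $q=h^C$, where $C$ is a large even absolute constant. It has characteristic 2, and it contains $\mathbb F_4$ and a subfield $H$ of size $h$.

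For a power of two $r$, write $M^{[r]}$ for the entrywise $r$-th power of a matrix. This operation respects sums and products. Degree means total degree unless stated otherwise. Distance means normalized Hamming distance.

A quantity is **moderate** if it is at most $h^{O(1)}$, and **negligible** if it is at most $h^{O(1)}q^{-\Omega(1)}$. The implied constants are absolute and *do not depend on $C$*. A moderate multiple of a negligible quantity is negligible. We choose $C$ last. Each of the finitely many moderate bounds below is then smaller than any required fixed power of $q$, and each negligible bound is smaller than $1/(4h)$.

We use four published facts.

**(T1) Schwartz–Zippel with multiplicities** [DKSS]. The multiplicities of the zeros in $\mathbb F^m$ of a nonzero polynomial of degree $D$ sum to at most $Dq^{m-1}$.

**(T2) Johnson bound** (see [AS]). If $\theta\ge2\sqrt{d/q}$, at most $2/\theta$ polynomials of degree at most $d$ agree with a given function on at least a $\theta$ fraction of $\mathbb F^m$.

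**(T3) Line-versus-point test** ([HKSS], strengthening [AS]). There is an absolute constant $\tau>0$ with the following property. Suppose no polynomial of degree at most $d$ agrees with $f:\mathbb F^m\to\mathbb F$ on more than a $\sigma$ fraction of points. Then, on a random line, the best agreement of $f$ with a univariate polynomial of degree at most $d$ has expectation at most $\sigma+O((d/q)^\tau)$.

**(T4) Effective Lang–Weil bound** [CM]. An absolutely irreducible polynomial over $\mathbb F$ of degree $D$ in $m+1$ variables has at most $q^m(1+D^2q^{-1/2}+5D^{13/3}q^{-1})$ zeros in $\mathbb F^{m+1}$.

## 3. Polynomials in minors

Let $y=(y_1,\dots,y_t)$ be a tuple of $a\times a'$ matrices of indeterminates, and put $y_{t+1}=y_1$. In this section $a$ and $a'$ are arbitrary positive integers.

Let $\mathcal M_D$ be the $\mathbb F$-span of all products of at most $D$ minors. Each minor may have any size and may come from any one of the $y_i$. The empty minor is $1$. Define
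$$\omega(M)=(M,M^{[p]},\dots,M^{[p^{t-1}]}),\qquad \Omega=\{\omega(M):M\in H^{a\times a'}\}.$$

On $\Omega$ we have $y_i^{[p]}=y_{i+1}$ for all $i$. Call a monomial *reduced* if all its exponents are below $p$. By base-$p$ expansion, the reduced monomials restrict to exactly the monomials in $M$ with exponents below $h$. They therefore form a basis of the functions $\Omega\to\mathbb F$.

**Lemma 4.** Every function $\Omega\to\mathbb F$ is the restriction of an element of $\mathcal M_{pt(a+a')}$. Such an element can be found in time $h^{O(aa')}$.

*Proof.* Order monomials by degree and then lexicographically, listing the variables of each $y_i$ row by row. The leading monomial of a minor is the product of its main diagonal. Any set of entries on one diagonal of $y_i$ is the main diagonal of a minor.

Let $\mu$ be a reduced monomial. For each $i$, each of the $a+a'-1$ diagonals of $y_i$, and each $1\le j<p$, consider the entries of that diagonal whose exponent in $\mu$ is at least $j$. Take the minor having these entries as its main diagonal. The product $\pi_\mu$ of all these minors has leading monomial $\mu$.

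On $\Omega$, every non-reduced monomial equals a reduced monomial of smaller degree. So on $\Omega$, the product $\pi_\mu$ equals $\mu$ plus a combination of smaller reduced monomials. The $\pi_\mu$ therefore form a basis, and we interpolate by solving a linear system. ∎

Write $\langle\cdot,\cdot\rangle$ for the entrywise inner product of matrices.

**Lemma 5.** If $G\in\mathcal M_D$ vanishes on $\Omega$, then
$$G=\sum_{i=1}^t\big\langle y_i^{[p]}-y_{i+1},\,G_i\big\rangle$$
for matrices $G_i$ with entries in $\mathcal M_{D(1+\lceil\log a\rceil+\lceil\log a'\rceil)}$.

*Proof.* If $a=a'=1$, then $\mathcal M_D$ consists of all polynomials of degree at most $D$. Repeatedly replace a factor $y_i^p$ by $y_{i+1}$. This gives quotients of degree at most $D$. The remainder is a combination of reduced monomials that vanishes on $\Omega$, so it is zero.

Otherwise, split the rows or the columns into two nearly equal parts. Then $\Omega=\Omega'\times\Omega''$. Laplace expansion gives $\mathcal M_D\subseteq\mathcal M_D'\otimes\mathcal M_D''$, where the primes refer to the two parts.

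Let $\mathcal K'\subseteq\mathcal M_D'$ and $\mathcal K''\subseteq\mathcal M_D''$ be the kernels of restriction to $\Omega'$ and $\Omega''$. The kernel of the tensor product of the two restriction maps is
$$\mathcal K'\otimes\mathcal M_D''+\mathcal M_D'\otimes\mathcal K'',$$
and it contains $G$. Apply induction to the elements of $\mathcal K'$ and $\mathcal K''$. The other tensor factor contributes at most $D$ further minors, while $\lceil\log a\rceil+\lceil\log a'\rceil$ drops by at least one in each part. ∎

## 4. The geometry

### 4.1 The group

Let $U$ be the group of block upper triangular matrices over $\mathbb F$ with identity diagonal blocks. The blocks are indexed by $0,\dots,t$ and have sizes
$$a_0=a,\qquad a_1=\dots=a_{t-1}=3,\qquad a_t=a.$$
The free matrix entries identify $U$ with an affine space of dimension $O(a^2)$. The entries of $x^{-1}$ are polynomials of degree at most $t$ in those of $x$. We write $x_{ij}$ for block $(i,j)$ of $x$.

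For $i<j$, let $e_{ij}(u,v)$ be the matrix with $uv^{\mathsf T}$ in block $(i,j)$ and zeros elsewhere. Then
$$e_{ij}(u,v)\,e_{jl}(u',v')=(v^{\mathsf T}u')\,e_{il}(u,v'),\tag{1}$$
and products with mismatched inner indices vanish. The commutator of $I+e_{ij}(u,v)$ and $I+e_{jl}(u',v')$ is $I$ plus the matrix in (1). It follows that the elements $I+e_{i-1,i}(u,v)$ generate $U$.

Consider tuples $\alpha=(\alpha_1,\dots,\alpha_t)$ and $\beta=(\beta_1,\dots,\beta_t)$ with $\alpha_i\in\mathbb F^{a_{i-1}}$ and $\beta_i\in\mathbb F^{a_i}$. Write $\alpha\perp\beta$ if $\beta_i^{\mathsf T}\alpha_{i+1}=0$ for all $1\le i<t$. In that case put
$$g(\alpha,\beta)=I+\sum_{i=1}^t e_{i-1,i}(\alpha_i,\beta_i).$$
By (1), if either argument is fixed, then $g$ is a homomorphism from the additive group of the other argument into $U$.

Let $\Pi_i$ be the diagonal projection onto the blocks $i,\dots,t$. For $1\le i\le t$, define the $a\times a$ matrix
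$$Y_i(x)=(x\Pi_ix^{-1})_{0t}=\sum_{j\ge i}x_{0j}(x^{-1})_{jt}.$$
Write $g=g(\alpha,\beta)=I+N$. Since $N^2=N\Pi_iN=0$, we have
$$g\Pi_ig^{-1}=\Pi_i+N\Pi_i-\Pi_iN=\Pi_i+e_{i-1,i}(\alpha_i,\beta_i).$$
This gives the key identity
$$Y_i(xg)=Y_i(x)+(x_{0,i-1}\alpha_i)\big(\beta_i^{\mathsf T}(x^{-1})_{it}\big).\tag{2}$$
The change in $Y_i$ has rank at most one, and it depends only on the $i$-th component of the move.

### 4.2 Patches

The right vertices of our game are the elements of the group $X=U\times U\times Z$, where $Z$ is the additive group
$$Z=\mathbb F^2\times\big(\mathbb F^{a\times6}\times\mathbb F^{6\times2a}\big)^{t-1}\times\mathbb F^{a\times2a}.$$
A *polynomial on $X$* is a polynomial in its $O(a^2)$ natural coordinates.

From now on, $\alpha$ and $\beta$ each denote a pair of tuples, one for each copy of $U$. Orthogonality is required in both copies, and $g(\alpha,\beta)\in U\times U$. Call $\alpha$ or $\beta$ a *frame* if all its vectors are nonzero. Frames $\beta$ and $\alpha$ define abelian subgroups of $X$:
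$$K_\beta=\{(g(\alpha',\beta),z):\alpha'\perp\beta,\ z\in Z\},\qquad K^\alpha=\{(g(\alpha,\beta'),z):\alpha\perp\beta',\ z\in Z\}.$$

We make these groups into $\mathbb F$-vector spaces by a **twisted scalar multiplication**. To form $s\star k$, multiply block $(i-1,i)$ of $k$ by $s^{1/p^{i-1}}$ in both copies of $U$, and multiply $z$ by $s$. The vector space axioms hold because each map $s\mapsto s^{1/p^{i-1}}$ is a field automorphism.

A *patch* is a coset $\xi K_\beta$ or $\xi K^\alpha$, regarded as an affine space with this structure. Degrees of functions on a patch, and of curves in a patch, always refer to the twisted structure. Two facts follow from the definition.

**(P1)** If $k\in K_\beta\cap K^\alpha$, then $s\mapsto\xi(s\star k)$ is the same parametrized line in $\xi K_\beta$ and in $\xi K^\alpha$.

**(P2)** If $\gamma$ is a curve of degree at most $r$ in a patch, then the natural coordinates of $\gamma(s^h)$ are polynomials of degree at most $rh$ in $s$.

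For $(x,x')\in U^2$, define the $a\times2a$ matrices
$$y_i(x,x')=\big[\,Y_i(x)\ \big|\ Y_i(x')\,\big]^{[p^{i-1}]},\qquad1\le i\le t.$$
From here on we use Section 3 with $a'=2a$.

**Lemma 6.** If $F\in\mathcal M_D$, then $F(y(x,x'))$ has degree at most $2D$ on every patch $\xi K_\beta$.

*Proof.* The entries of $\alpha_i^{[p^{i-1}]}$ are linear functions on $K_\beta$. So by (2), on the patch we have $y_i=B+uv$. Here $B$ is constant, $v$ is a constant $2\times2a$ matrix, and $u$ is an $a\times2$ matrix of linear functions.

Expand a minor of $y_i$ multilinearly in its rows. Terms with three or more rows from $uv$ vanish. So each minor has degree at most 2. ∎

Finally, define $\zeta(x,x')=(0,0,(u_i,v_i)_{i<t},w)\in Z$ by
$$u_i=[\,x_{0i}\mid x'_{0i}\,]^{[p^i]},\qquad v_i=\mathrm{diag}\big((x^{-1})_{it},(x'^{-1})_{it}\big)^{[p^i]},\qquad w=y_t^{[p]}-y_1.$$
Since $Y_i(x)-Y_{i+1}(x)=x_{0i}(x^{-1})_{it}$, we have
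$$u_iv_i=y_i^{[p]}-y_{i+1}\qquad(1\le i<t).\tag{3}$$
The entries of $y(x,x')$ and $\zeta(x,x')$ are polynomials of moderate degree.

For $M\in H^{a\times a}$, let $x_M\in U$ be the identity plus $M$ in block $(0,t)$. Then $Y_i(x_M)=M$ for all $i$, and
$$y(x_M,x_{M'})=\omega([M\mid M']),\qquad \zeta(x_M,x_{M'})=0.\tag{4}$$

## 5. The game

Identify the vertices of the given simple graph with distinct nonzero elements of $S=H^{a\times a}$. For $M,M'\in S$, define
$$\phi_{M,M'}(T,T')=\begin{cases}T^3-1&\text{if $M$ is a vertex and }M'=0,\\ T-T'&\text{if $M=M'$ is a vertex},\\ T^2+TT'+T'^2&\text{if $\{M,M'\}$ is an edge},\\ 0&\text{otherwise.}\end{cases}$$
Two cube roots of unity satisfy $T^2+TT'+T'^2=0$ exactly when they are distinct. So the graph is 3-colorable if and only if there are functions $f,f':S\to\mathbb F$ with
$$\phi_{M,M'}(f(M),f'(M'))=0\qquad\text{for all }M,M'\in S.\tag{5}$$

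Put
$$D_0=3pat,\qquad D_1=8D_0(1+\lceil\log a\rceil),\qquad d=14(D_1+1).$$
Use Lemma 4 to compute a polynomial $\Phi(y;T,T')$ of degree at most 3 in $T,T'$, with coefficients in $\mathcal M_{D_0}$, such that
$$\Phi(\omega([M\mid M']);T,T')=\phi_{M,M'}(T,T').$$

Let $b,b'\in Z$ be the unit vectors of the factor $\mathbb F^2$, and fix distinct $s_1,\dots,s_6\in\mathbb F$. An edge of the game is sampled as follows, with all choices uniform.

1. Choose $(x,x')\in U^2$, a frame $\beta$, and $\alpha\perp\beta$ (not necessarily a frame). Write $g(\alpha,\beta)=(g,g')$.
2. Form the following six points of the patch $(x,x',0)K_\beta$:
$$\begin{aligned}\xi_1&=(x,x',b),&\xi_3&=(x,x'g',b),&\xi_5&=(x,x',0),\\ \xi_2&=(x,x',b'),&\xi_4&=(xg,x',b'),&\xi_6&=(x,x',\zeta(x,x')).\end{aligned}$$
3. Choose a curve $\gamma$ of degree at most 7 in this patch with $\gamma(s_j)=\xi_j$ for all $j$.
4. Choose $s\in\mathbb F$.

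Call $(T_1,\dots,T_6)\in\mathbb F^6$ *valid* if
$$T_3=T_1,\qquad T_4=T_2,\qquad T_5=0,\qquad T_6=\Phi(y(x,x');T_1,T_2).\tag{6}$$

The **left vertex** is $(x,x',\alpha,\beta,\gamma)$. Its labels are the univariate polynomials $\lambda$ of degree at most $d$ for which $(\lambda(s_1),\dots,\lambda(s_6))$ is valid. The **right vertex** is $\gamma(s)\in X$, with label set $\mathbb F$. The edge carries the map $\lambda\mapsto\lambda(s)$.

There are $q^{O(a^2)}=h^{O(a^2)}$ equally likely edges. A left label has at most $(d+1)\log q=O(pat\log a\log h)$ bits. This gives the size and time bounds of Theorem 3.

**Completeness.** Suppose $f,f'$ satisfy (5). By Lemma 4, interpolate $f$ by $F\in\mathcal M_{D_0}$ using only the left halves of the $y_i$. Interpolate $f'$ by $F'\in\mathcal M_{D_0}$ using only the right halves.

Then $G=\Phi(y;F,F')$ lies in $\mathcal M_{4D_0}$ and vanishes on $\Omega$. Lemma 5 gives matrices $G_i$ with entries in $\mathcal M_{D_1}$. For an arbitrary $z=(c,c',(u_i,v_i)_{i<t},w)\in Z$, and with $y=y(x,x')$, define
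$$A(x,x',z)=cF(y)+c'F'(y)+\sum_{i<t}\langle u_iv_i,G_i(y)\rangle+\langle w,G_t(y)\rangle.$$

By Lemma 6, $A$ has degree at most $2D_1+2$ on each patch $\xi K_\beta$. So $A\circ\gamma$ has degree at most $d$.

The values $A(\xi_j)$ are valid. The first two conditions in (6) hold because $F(y)$ depends only on $x$, and $F'(y)$ only on $x'$. The third is immediate. The fourth follows from (3) and the identity of Lemma 5. Hence the labels $A$ and $A\circ\gamma$ satisfy every edge.

## 6. Soundness

Fix an arbitrary right labeling $A:X\to\mathbb F$. For a patch $\mathcal P$, let $\mathrm{List}_\theta(\mathcal P)$ be the set of polynomials of degree at most $d$ on $\mathcal P$ that agree with $A$ on at least a $\theta$ fraction of $\mathcal P$. A point $\xi\in\mathcal P$ is *$\theta$-explained* if $A(\xi)=F(\xi)$ for some $F$ in this list.

The first lemma uses the standard re-randomization argument from low-degree testing.

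**Lemma 7.** Let $\theta\ge q^{-1/4}$ and $0\le r\le6$, and fix points $\xi_1,\dots,\xi_r$ in a patch $\mathcal P$. Let $\gamma$ be a uniform curve of degree at most $r+1$ in $\mathcal P$ with $\gamma(s_j)=\xi_j$ for $j\le r$. Then
$$\mathbb E_\gamma\max_{\deg\lambda\le d}\ \Pr_s\big[\lambda(s)=A(\gamma(s))\text{ and $\gamma(s)$ is not $\theta$-explained}\big]\le2\theta+\text{negligible}.$$

*Proof.* Identify $\mathcal P$ with $\mathbb F^m$. Form $A'$ from $A$ by replacing the values at explained points with independent uniform values.

A fixed polynomial of degree at most $d$ agrees with $A$ on fewer than $\theta q^m$ unexplained points. By Hoeffding's inequality, it agrees with $A'$ on more than $\theta q^m$ explained points with probability at most $\exp(-\theta^2q^m/2)$. There are at most $q^{(d+1)^m}\le\exp(q^{m/4}\ln q)$ such polynomials. By a union bound, we can fix $A'$ so that each of them has agreement at most $2\theta$ with it.

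Put $\chi(s)=\prod_{j\le r}(s-s_j)$ and fix one admissible curve $\gamma_0$. Then
$$\gamma(s)=\gamma_0(s)+\chi(s)(v_0+sv_1)$$
with $v_0,v_1\in\mathbb F^m$ uniform. Define $B(s,v)=A'(\gamma_0(s)+\chi(s)v)$ on $\mathbb F^{1+m}$. Considering each $s$ separately, we see that every polynomial of degree at most $d$ has agreement at most $2\theta+6/q$ with $B$.

Now $A'\circ\gamma$ is the restriction of $B$ to the line $s\mapsto(s,v_0+sv_1)$. Lines of this form make up all but at most a $1/q$ fraction of the lines in $\mathbb F^{1+m}$. Apply (T3), and recall that $A'=A$ at unexplained points. ∎

The following theorem is proved in Section 7.

**Theorem 8 (agreement).** Let $\theta=1/(8h)$. There are polynomials $P_1,\dots,P_\ell$ on $X$, of moderate degree and with $\ell\le4/\theta$, such that the following holds. For a uniform $\xi\in X$ and a uniform frame $\beta$, except with negligible probability,
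$$\{F(\xi):F\in\mathrm{List}_\theta(\xi K_\beta)\}\subseteq\{P_1(\xi),\dots,P_\ell(\xi)\}.$$

**Lemma 9.** Suppose the graph is not 3-colorable, and let $P$ be a polynomial of moderate degree on $X$. Then $(P(\xi_1),\dots,P(\xi_6))$ is valid with only negligible probability.

*Proof.* For nonzero $\beta_i\in\mathbb F^3$, the cross product map $\nu\mapsto\beta_i\times\nu$ is linear with image $\beta_i^\perp$. So in each copy we may sample $\alpha_{i+1}$ as $\beta_i\times\nu_i$ with $\nu_i$ uniform.

Each condition in (6) then says that a polynomial of moderate degree in $(x,x',\beta,\alpha_1,\nu)$ vanishes. These variables are uniform, conditioned on $\beta$ being a frame, an event of probability at least $1/2$. By (T1), it suffices to show that one of the four polynomials is nonzero.

Suppose all four vanish identically. Then $P(x,x',b)$ is invariant under right multiplication of $x'$ by every $I+e_{i-1,i}(u,v)$, since each such element is a possible value of $g'$. These elements generate $U$, so $P(x,x',b)=f(x)$ for some function $f$. Likewise $P(x,x',b')=f'(x')$.

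By (4) and the last two conditions in (6),
$$\phi_{M,M'}\big(f(x_M),f'(x_{M'})\big)=P(x_M,x_{M'},0)=0$$
for all $M,M'\in S$. This is a solution of (5), a contradiction. ∎

*Proof of soundness in Theorem 3.* Suppose the graph is not 3-colorable, and fix any labeling. Take $\theta$ and $P_1,\dots,P_\ell$ from Theorem 8. A satisfied edge has $\lambda(s)=A(\gamma(s))$, and it falls into one of three cases.

1. *The point $\gamma(s)$ is not $\theta$-explained in its patch.* By Lemma 7, such satisfied edges have probability at most $2\theta$ plus a negligible term.

2. *The point is explained, but $A(\gamma(s))\ne P_j(\gamma(s))$ for all $j$.* For $s\notin\{s_1,\dots,s_6\}$, the pair $(\gamma(s),\beta)$ is uniform. By Theorem 8, this case has negligible probability.

3. *We have $\lambda(s)=P_j(\gamma(s))$ for some $j$.* Fix $j$. By Lemma 9, except with negligible probability, $\lambda$ and $P_j\circ\gamma$ differ at one of $s_1,\dots,s_6$. The map $s\mapsto s^h$ permutes $\mathbb F$, so by (P2), $\lambda(s^h)-P_j(\gamma(s^h))$ is then a nonzero polynomial of moderate degree. Thus $\lambda$ and $P_j\circ\gamma$ agree on a negligible fraction of $\mathbb F$. Summing over $j$ leaves a negligible bound.

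The value is therefore at most $2\theta+1/(4h)=1/(2h)$. ∎

## 7. Proof of the agreement theorem

We first show that a function which is close to low degree on most patches is close to a global polynomial (Proposition 12). We then apply this to the symmetric functions of the local lists.

### 7.1 An axis-parallel test

The following is a version of the test of [BFL, FGLSS].

**Lemma 10.** Let $q\ge4r(D+1)$ and $f:\mathbb F^r\to\mathbb F$. Suppose $f_i$ has degree at most $D$ on every line in coordinate direction $i$, and put $\eta=\sum_i\mathrm{dist}(f,f_i)$. Then $f$ is within distance $40(D+1)\eta$ of a polynomial with individual degrees at most $D$.

*Proof.* We first claim that if such a polynomial $P$ has $\mu=\mathrm{dist}(f,P)\le1/2$, then $\mu\le4\eta$.

On a line in direction $i$, let $\sigma$ and $\sigma'$ be the densities of $\{f\ne P\}$ and $\{f\ne f_i\}$. If $f_i=P$ on the line, then $\sigma=\sigma'$. Otherwise $1-\sigma\le\sigma'+D/q$. In both cases $\sigma(1-\sigma)\le\sigma'+\sigma D/q$. The Efron–Stein inequality for the indicator of $\{f\ne P\}$ now gives
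$$\mu(1-\mu)\le\eta+r\mu D/q\le\eta+\mu/4,$$
which proves the claim.

Put $\tau_m=(1-\frac1{2r})^m/(20(D+1))$. We show by induction on $m\le r$ that, in dimension $m$, the bound $\eta\le\tau_m$ implies distance at most $4\eta$. The case $m=0$ is trivial.

For the inductive step, slice by the last coordinate. By Markov's inequality, on at least $q/(2r)\ge D+1$ slices the sum of the $m$ distances is at most $\tau_{m-1}$. On each such slice, induction shows that $f_m$ is within $5\tau_0$ of a polynomial with individual degrees at most $D$.

Interpolate $D+1$ of these polynomials in the last coordinate to obtain $P$. Then $\mathrm{dist}(f_m,P)\le5(D+1)\tau_0=1/4$. So $\mathrm{dist}(f,P)\le1/2$, and the claim completes the induction.

Finally, if $\eta>\tau_r\ge1/(40(D+1))$, the lemma is trivial. ∎

### 7.2 A test on the Heisenberg group

In this subsection $x,y,z$ are scalar variables. A line *of the first kind* in $\mathbb F^3$ has the form $s\mapsto(s,y,z)$. A line *of the second kind* has the form $s\mapsto(x,s,z+xs)$.

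Codes defined by these lines were studied in [BHPJ, DLZ]. As in [DLZ], we analyze the test by the Polishchuk–Spielman method [PS]. We need characteristic 2 and a linear error bound, so we give a full proof.

**Lemma 11.** There is an absolute constant $C_0$ such that the following holds for integers $1\le D\le q/1000$. Let $f_1$ and $f_2$ have degree at most $D$ on all lines of the first and second kind, respectively. Then $f_1$ is within distance $C_0(\mathrm{dist}(f_1,f_2)+q^{-1/2})$ of a polynomial of $z$-degree at most $2D$.

*Proof.* Put $P^*(x,y,z)=P(y,x,xy+z)$. This is a ring involution, on polynomials and on functions, and it exchanges the two kinds of lines. Define the *width* of a polynomial $P$ to be $\max(\deg_xP,\deg_xP^*)$.

**Step 1. A polynomial of width at most $w$ has $z$-degree at most $2w$ and total degree at most $3w$.**

Give $x,y,z$ the bidegrees $(1,0),(0,1),(1,1)$. The involution swaps the two degrees, so each bihomogeneous component has width at most $w$.

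A nonzero component has the form $x^iy^j\varphi(z/(xy))$ with $\deg\varphi\le\min(i,j)$. Its image is $y^ix^j\varphi(1+z/(xy))$. Hence $\varphi$ vanishes to order at least $i-w$ at $0$, and to order at least $j-w$ at $1$.

It follows that $i+j-2w\le\min(i,j)$, so $i,j\le2w$. Every monomial thus has degree at most $w$ in $x$, and joint degree at most $2w$ in $y,z$.

**Step 2. If a function $f$ has degree at most $w<q/4$ on all lines of both kinds, then it is represented by a polynomial of width at most $w$.**

Assume $f\ne0$. Let $P$ and $Q$ be the polynomials with individual degrees below $q$ that represent $f$ and $f^*$. Both have $x$-degree at most $w$. For fixed $x,y\in\mathbb F$, the equality $Q(x,y,z)=P(y,x,xy+z)$ holds in $\mathbb F[z]$. So $P$ and $Q$ have the same $z$-degree $J$.

Suppose $J\le q/2$. The polynomial $Q^*$ has joint degree at most $w+J<q$ in $y,z$. The same holds for $P$, which is the reduction of $Q^*$ modulo $x^q-x$. It follows that all individual degrees of $P^*$ are at most $w+J<q$. Hence $P^*=Q$, as required.

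Suppose instead that $J>q/2$. Apply the Hasse derivative of order $J-q/2$ in $z$ to both $P$ and $Q$. This operator commutes with translations in $z$ and does not raise $x$-degrees. So the results again represent a function satisfying the hypothesis, together with its image under $*$. Their $z$-degree is exactly $q/2$, because $\binom J{q/2}$ is odd. The previous case and Step 1 give $q/2\le2w$, a contradiction.

**Step 3. An error locator.**

Let $\eta=\mathrm{dist}(f_1,f_2)$. We take $C_0=10^{10}$, so we may assume $\eta\le10^{-10}$. Put $k=\lfloor q/1000\rfloor$.

The monomials $x^iy^jz^l$ with $i\le k$ and $j+l\le k$ have width at most $k$, and there are at least $(k+1)^3/2>\eta q^3$ of them. So some nonzero polynomial $E$ of width at most $k$ vanishes wherever $f_1\ne f_2$.

By Step 2, the function $Ef_1=Ef_2$ is represented by a polynomial $P$ of width at most $2k$. For all $y,z\in\mathbb F$, we have the identity
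$$P(\cdot,y,z)=E(\cdot,y,z)\,f_1(\cdot,y,z)\quad\text{in }\mathbb F[x].\tag{7}$$
The same identity holds for $P^*,E^*,f_2^*$. By Step 1, $E$ and $E^*$ have degree at most $3k$, while $P$ and $P^*$ have degree at most $6k$.

**Step 4. $E$ divides $P$.**

Suppose not, and write $P/E=P_0/E_0$ in lowest terms. By Step 1, $E_0$ has width $w\ge1$ and degree at most $3w$. Applying $*$ and exchanging the roles of $f_1,f_2$ if necessary, we may assume $\deg_xE_0=w$. Put $w'=\deg_xP_0\le2k$.

For at least half of the pairs $(y,z)$, the leading $x$-coefficient of $E$ is nonzero. At such a pair, $E_0(\cdot,y,z)$ has degree $w$ and divides $P_0(\cdot,y,z)$, by (7). All rows of the $(w+w')\times(w+w')$ Sylvester matrix of $E_0,P_0$ are then multiples of $E_0(\cdot,y,z)$. So this matrix has corank at least $w$ there, and its determinant vanishes there with multiplicity at least $w$.

This determinant is the resultant $\mathrm{Res}_x(E_0,P_0)$. It is a nonzero polynomial in $y,z$ of degree at most $w'\cdot3w+w\cdot6k\le12kw$. By (T1), $wq^2/2\le12kwq$. This contradicts $k\le q/1000$.

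**Step 5. The distance bound.**

Let $F=P/E$. Call a line of the first kind *bad* if $f_1$ and $F$ differ on it. Define bad lines of the second kind using $f_2$. By (7) and (T1), at most a $3k/q\le0.003$ fraction of the lines of each kind are bad.

For $i>D$, the coefficient of $x^i$ in $F$ or in $F^*$ has degree at most $6k$ and vanishes on at least a $0.997$ fraction of $\mathbb F^2$. It is therefore zero. So $F$ has width at most $D$, and $\deg_zF\le2D$ by Step 1.

Let $\mu$ be the fraction of bad lines of the first kind. Consider a random line of the second kind, and let $\sigma$ be the fraction of its points that lie on bad lines of the first kind. The values $z+xs$ for distinct $s$ are pairwise independent and uniform. So $\sigma$ has mean $\mu$ and variance at most $1/q$. A random point therefore lies on bad lines of both kinds with probability at most $0.003\mu+q^{-1/2}$.

On the other hand, $f_1\ne F$ on at least a $0.999\mu$ fraction of points. At such a point, $f_1\ne f_2$ unless both lines through it are bad. Hence $\eta\ge\mu/2-q^{-1/2}$, and
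$$\mathrm{dist}(f_1,F)\le\mu\le2(\eta+q^{-1/2}).\qquad∎$$

### 7.3 From patches to a global polynomial

**Proposition 12.** Let $D\ge1$ be moderate and let $f:X\to\mathbb F$. Suppose that on a random patch $\xi K_\beta$, the expected distance $\eta$ of $f$ from polynomials of degree at most $D$ is negligible. Then $f$ is at negligible distance from a polynomial of moderate degree on $X$.

*Proof.* Fix one copy of $U$, viewed as a subgroup of $X$. For $i<j$, let $\eta_{ij}(D')$ be the expected distance of the function
$$s\mapsto f\big(\xi(I+s\,e_{ij}(u,v))\big)$$
from polynomials of degree at most $D'$. Here $\xi$ is uniform, and $u,v$ are independent uniform nonzero vectors.

*Adjacent blocks.* Choose a uniform frame $\beta$, and put $v=\beta_i$. Choose a uniform nonzero $u$ orthogonal to $\beta_{i-1}$, with no orthogonality condition if $i=1$. Then $(u,v)$ has the required distribution. Moreover,
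$$I+s\,e_{i-1,i}(u,v)=s^{p^{i-1}}\star\big(I+e_{i-1,i}(u,v)\big)\in K_\beta.$$
Restricting the best polynomial on $\xi K_\beta$ to this line gives $\eta_{i-1,i}(hD)\le\eta$.

*Distant blocks.* Let $i<j<l$. Choose nonzero vectors $u,v,u',v'$ uniformly subject to $v^{\mathsf T}u'=1$, and put
$$N_1=e_{ij}(u,v),\qquad N_2=e_{jl}(u',v'),\qquad N_3=N_1N_2=e_{il}(u,v').$$
Each of the pairs $(u,v)$, $(u',v')$ and $(u,v')$ is uniform. Consider the function on $\mathbb F^3$ given by
$$\tilde f(x,y,z)=f\big(\xi(I+xN_1+yN_2+zN_3)\big).$$
Right multiplication by $I+sN_1$, $I+sN_2$ and $I+sN_3$ sends $(x,y,z)$ respectively to
$$(x+s,y,z),\qquad(x,y+s,z+xs),\qquad(x,y,z+s).$$
Let $f_1,f_2$ be the nearest functions to $\tilde f$ that have degree at most $D'$ on the lines of the first and second kind, respectively. Applying Lemma 11 and averaging gives, for moderate $D'$,
$$\eta_{il}(2D')\le(C_0+1)\big(\eta_{ij}(D')+\eta_{jl}(D')+q^{-1/2}\big).$$
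By induction on $r\le\lceil\log t\rceil$, splitting intervals in half, we obtain
$$\eta_{ij}(2^rhD)\le(3C_0+3)^r(\eta+q^{-1/2})\qquad\text{whenever }j-i\le2^r.$$
So $\eta_{ij}(2thD)\le t^{O(1)}(\eta+q^{-1/2})$ for all $i<j$, which is negligible.

*Natural coordinates.* Fix $j$, and let $\mathcal N_j$ be the space of matrices supported on the blocks $(i,j)$ with $i<j$. For $N,N'\in\mathcal N_j$ we have $(I+N)(I+N')=I+N+N'$.

Choose an independent uniform basis of each $\mathbb F^{a_i}$. The matrices $e_{ij}(u,v)$, with $u$ and $v$ ranging over basis vectors, form a basis of $\mathcal N_j$. Apply Lemma 10 in this basis to $N\mapsto f(\xi(I+N))$, and average over $\xi$ and the bases. The expected distance of this function from polynomials of moderate degree is negligible.

For $x\in U$, the map $N\mapsto x+xN$ is an affine bijection from $\mathcal N_j$ onto the elements of $U$ that agree with $x$ outside block column $j$. So for each coordinate in that block column, $f$ is at negligible distance from a function of moderate degree in that coordinate.

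This holds for every $j$ and for both copies of $U$. It also holds for the coordinates of $Z$, whose lines lie in patches. A final application of Lemma 10, to all coordinates of $X$, finishes the proof. ∎

### 7.4 Proof of Theorem 8

Choose $\delta$ uniformly in $[\theta/2,\theta]$. For $K=K_\beta$ or $K=K^\alpha$, put
$$V(\xi,K)=\{F(\xi):F\in\mathrm{List}_\delta(\xi K)\}.$$
By (T2), these lists have size at most $L=4/\theta$. For a parametrized line $\gamma$, let $\mathrm{List}_\delta(\gamma)$ be the set of univariate polynomials of degree at most $d$ with agreement at least $\delta$ with $A\circ\gamma$.

**Step 1. A random line sees the list of its patch.** Fix a patch $\mathcal P$, and let $\gamma$ be a uniform curve of degree at most 1 in it. We claim that, except with negligible probability over $\gamma$ and $\delta$,
$$\mathrm{List}_\delta(\gamma)=\{F\circ\gamma:F\in\mathrm{List}_\delta(\mathcal P)\}.\tag{8}$$

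Put $\theta_0=q^{-1/4}$ and $\mathcal L=\mathrm{List}_{\theta_0}(\mathcal P)$, so that $|\mathcal L|\le2q^{1/4}$. Apply Lemma 7 with $r=0$, followed by Markov's inequality. Except with negligible probability, every $\lambda$ of degree at most $d$ has agreement below $\theta/4$ with $A\circ\gamma$ at points that are not $\theta_0$-explained.

In that event, each $\lambda\in\mathrm{List}_\delta(\gamma)$ agrees with $F\circ\gamma$, for some $F\in\mathcal L$, on at least a $\theta/(4|\mathcal L|)>d/q$ fraction of $\mathbb F$. Hence $\lambda=F\circ\gamma$.

For each $F\in\mathcal L$, pairwise independence shows that its agreements with $A$ on $\gamma$ and on $\mathcal P$ differ by at most $q^{-1/2}$ in expectation. So $\delta$ lies between these two numbers with probability at most $2q^{-1/2}/\theta$. The union bound over $\mathcal L$ is $4q^{-1/4}/\theta$, which is negligible. Outside these events, (8) holds.

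**Step 2. The set of values does not depend on the frame.** Choose $\xi\in X$, $z\in Z$, and a pair of frames $\alpha\perp\beta$, all uniformly. Put $k=(g(\alpha,\beta),z)$.

Given $\beta$, the element $k$ is within statistical distance $O(t/q)$ of uniform on $K_\beta$. Given $\alpha$, the same holds for $K^\alpha$. By (P1), we can apply (8) to the line $s\mapsto\xi(s\star k)$ in both patches. Evaluating at $s=0$ gives
$$V(\xi,K_\beta)=V(\xi,K^\alpha)$$
except with negligible probability.

Now, given $\alpha$, choose two frames $\beta,\beta'$ orthogonal to it, independently. Then $V(\xi,K_\beta)=V(\xi,K_{\beta'})$ except with negligible probability.

The pair $(\beta,\beta')$ is within statistical distance $O(t/q)$ of two independent uniform frames. Indeed, in each block of size 3, the vectors $\beta_i,\beta'_i$ are linearly independent with probability $1-O(1/q)$. Conditioned on this, they are uniform among linearly independent pairs. Different blocks are independent, and the last block is unconstrained.

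By averaging, fix $\delta$ and $\beta'$ so that $V(\xi):=V(\xi,K_{\beta'})$ satisfies
$$V(\xi)=V(\xi,K_\beta)\tag{9}$$
for all but a negligible fraction of pairs $(\xi,\beta)$.

**Step 3. The symmetric functions are global polynomials.** Let $W$ be an indeterminate, and define
$$R_\xi(W)=\prod_{v\in V(\xi)}(W-v).$$
On any patch, some two members of the list take the same value on at most an $L^2d/q$ fraction of points. So by (9), except with negligible probability,
$$R_\xi(W)=\prod_{F\in\mathrm{List}_\delta(\xi K_\beta)}(W-F(\xi)).$$
Each of the $L+1$ coefficients of $R_\xi$, as a function of $\xi$, therefore satisfies the hypothesis of Proposition 12 with $D=Ld$.

We obtain a polynomial $R(\xi,W)$ of moderate degree, with $W$-degree $\ell\le L$, such that $R(\xi,\cdot)=R_\xi$ for all but a negligible fraction of points $\xi$. Call these points *good*.

Since $R_\xi$ is monic, the coefficient of $W^\ell$ in $R$ takes only the values $0$ and $1$ at good points. By (T1), it is the constant $1$. So at every good point, $R(\xi,\cdot)$ has exactly $\ell$ distinct roots in $\mathbb F$, namely the elements of $V(\xi)$.

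**Step 4. Factoring.** Factor $R$ over $\overline{\mathbb F}$ into irreducible polynomials that are monic in $W$.

Each pair $(\xi,v)$ with $\xi$ good and $v\in V(\xi)$ is a zero of exactly one factor, because $v$ is a simple root. The Galois group permutes the factors and fixes this pair. So that factor has coefficients in $\mathbb F$.

There are $(1-\text{negligible})\,\ell|X|$ such pairs. By (T4), each factor accounts for at most $(1+\text{negligible})|X|$ of them. Since $\ell$ is moderate, at least $\ell$ factors must be defined over $\mathbb F$. Each has positive $W$-degree, so
$$R(\xi,W)=\prod_{j=1}^{\ell}\big(W-P_j(\xi)\big)$$
for polynomials $P_j$ over $\mathbb F$ of moderate degree.

Thus $V(\xi)=\{P_1(\xi),\dots,P_\ell(\xi)\}$ at good points. Since $\mathrm{List}_\theta\subseteq\mathrm{List}_\delta$, equation (9) proves Theorem 8. This completes the proofs of Theorems 1–3. ∎
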